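\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Nakano semi-positivity and unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{defi}[tm]{Definition}
\newtheorem{qu}[tm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\e}{\epsilon}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fin}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
To every finite system of polynomial equations in unitary matrices we attach a vector bundle $E$ on a rational projective threefold such that $E^{\oplus k}$ carries a Nakano-semi-positive metric if and only if the system can be solved in $U(k)$. It follows that Nakano-semi-positivity does not pass from $E\oplus E$ to $E$, that it does not descend along \'etale double covers, and that no algorithm decides whether some $E^{\oplus k}$ is Nakano-semi-positive. We also prove that, for every $t\geq 2$, $t$-nefness neither descends along \'etale double covers nor passes to direct summands. This answers a question of de Cataldo.
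\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In higher rank, the hypothesis under which the $L^2$-estimates for $d''$ hold is Nakano-semi-positivity. De Cataldo \cite{dC} studied the scale of $t$-semi-positivity conditions, which runs from Griffiths' notion ($t=1$) to Nakano's ($t=N$, the minimum of the dimension and the rank). He introduced their closures, the {\em $t$-nef} bundles, and extended the effective results on adjoint line bundles to $N$-nef bundles. He also observed that these conditions are hard to verify by algebraic means. One would like a criterion for them, or at least a supply of formal rules.

For $t=1$ the expected criterion fails: by Du and Xie \cite{DX} there are ample bundles with no Griffiths-semi-positive metric; see also \cite{OA}. The formal rules, however, survive. Griffiths-semi-positivity is a convex condition on the dual metric; it passes to quotients and can be averaged over a finite \'etale cover.

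Nakano's condition does not pass to quotients. On the other hand, the vanishing and global generation theorems that it implies do pass to direct summands. This suggests the following test.

\begin{qu}
\label{q}
Do the conditions with $t>1$ pass to direct summands? Do they descend along finite surjective maps?
\end{qu}

For $t$-nefness, descent is asked for in \cite{dC}, Question 3.2.3, and the statement on summands is asserted in \cite{dC}, Proposition 3.2.4.(5). We show that the answers are negative. For Nakano-semi-positivity the failure is as general as it can be.

\medskip
\noindent
{\bf Universality} (Theorem \ref{main}). {\em Given a finite system of polynomial equations in unitary matrices and their adjoints, there is a vector bundle $E$ on a non-singular rational projective threefold such that, for every $k\geq 1$, the bundle $E^{\oplus k}$ is Nakano-semi-positive if and only if the system has a solution in $U(k)$.}

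\medskip
For the equation $U_1U_2=-U_2U_1$, the bundle $E^{\oplus k}$ is Nakano-semi-positive exactly when $k$ is even. Hence no criterion that fails to distinguish $E$ from $E\oplus E$ can characterize Nakano-semi-positivity. This rules out every criterion in terms of the vanishing of cohomology, global generation, nefness or slopes of twists and pull-backs of $E$. Combined with a theorem of Slofstra, the result also shows that the semi-positivity of some $E^{\oplus k}$ is undecidable; see Corollary \ref{conseq}.

Our second result concerns the closed conditions and has a different proof.

\medskip
\noindent
{\bf Failure of descent} (Theorem \ref{descent}). {\em For every $t\geq 2$ there is a vector bundle on a projective manifold which is not $t$-nef, but becomes $t$-nef on an \'etale double cover. Moreover, a direct summand of a $t$-nef bundle need not be $t$-nef.}

\medskip
In these last examples $t<N$. We have not been able to settle Question \ref{q} for $N$-nefness or for strict Nakano-positivity. Nor do we treat the other half of \cite{dC}, Question 3.2.3, which concerns $1$-nefness and maps that are not finite.

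Several ingredients have antecedents. The orthogonal splitting of a flat quotient of a semi-positive bundle is the mechanism of Fujita's decomposition; see \cite{CK}. The bundles of \S\ref{quadric} are simple cases of Klyachko's toric bundles \cite{Kl}. The encoding of equations by subspaces is in the tradition of von Staudt and Mn\"ev; compare \cite{Pa} for toric bundles, and \cite{Bo} for conditional independence relations on positive definite matrices.

\medskip
Here is the plan. \S{\bf 1} recalls the results that we quote. In \S{\bf 2} we show that a Nakano-semi-positive metric on a certain split bundle over $\PP^1\times\PP^1$ forces two orthogonal projections to commute. In \S{\bf 3} we express arbitrary equations through such commutations, and impose all of them on one threefold. \S{\bf 4}, which is independent of \S\S2--3, deals with $t$-nefness.

\section{Notation and preliminaries}

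We use the conventions of \cite{dC}. In particular, metrics are only assumed to be of class $\mathcal C^2$; those we construct are $\mathcal C^\infty$. Let $(E,h)$ be a holomorphic hermitian bundle with Chern connection $D$. In local coordinates put $R_{i\bar j}=[D_i,D_{\bar j}]$. The curvature form on $T_X\otimes E$ is
$$
\Theta_h(E)\Big(\sum_i\partial_i\otimes u_i\Big)=\sum_{i,j}h(R_{i\bar j}u_i,u_j).
$$
The symbol $\geq_t$ denotes an inequality on tensors of rank at most $t$. We write $\omega$ also for $\omega\otimes{\rm Id}_E$.

The bundle $E$ is {\em $t$-semi-positive} if $\Theta_h(E)\geq_t0$ for some $h$. It is {\em Nakano-semi-positive} if this holds for tensors of all ranks. On a compact manifold with hermitian metric $\omega$, it is {\em $t$-nef} if for each $\e>0$ some metric satisfies $\Theta_h(E)\geq_t-\e\omega$. All these properties are preserved by pull-back. An extension of $t$-nef bundles is $t$-nef (\cite{dC}, Proposition 3.2.4.(4)).

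\medskip
\noindent
{\bf Sub-bundles and quotients.} Let $F\subset E$ be a sub-bundle with second fundamental form $\beta=\sum\beta_i\,dz_i$, and identify $E/F$ with $F^\perp$. For $u=\sum\partial_i\otimes u_i\in T_X\otimes F$, $\xi\in T_X$ and $v\in F^\perp$ we have (\cite{De}, \S6)
\begin{align}
\Theta(F)(u)&=\Theta(E)(u)-\Big|\sum\beta_iu_i\Big|^2,\label{sub}\\
\Theta(E/F)(\xi\otimes v)&=\Theta(E)(\xi\otimes v)+|\beta(\xi)^*v|^2.\label{quot}
\end{align}

\noindent
{\bf $L^2$-estimates.} Let $(E,h)$ be a hermitian bundle on a ball $\BB\subset\C^t$. Consider the following property.

\smallskip
\noindent
$(L^2)$ For every smooth strictly plurisubharmonic (psh) function $\psi$ on $\BB$ and every smooth, compactly supported, $d''$-closed $(t,1)$-form $f$ with values in $E$, there is $u$ with $d''u=f$ and
$$
\int_\BB|u|^2_h\,e^{-\psi}dV\leq\int_\BB|f|^2_h\,e^{-\psi}dV.
$$
Here norms of forms and volumes refer to the metric $id'd''\psi$.

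\smallskip
\noindent
If $h$ is Nakano-semi-positive, then $(L^2)$ holds \cite{De}. Conversely, if $h$ is $\mathcal C^\infty$ and $(L^2)$ holds, then $h$ is Nakano-semi-positive (\cite{DNWZ}, Theorem 1.1).

\medskip
\noindent
{\bf Uniform integrability.} If psh functions $\varphi_j$ converge in $L^1_{\rm loc}$ to a smooth function $\varphi$, then $e^{-p\varphi_j}\to e^{-p\varphi}$ in $L^1_{\rm loc}$ for every $p>0$. This is a case of \cite{DK}, Theorem 0.2.

\section{Pairs of subspaces and the quadric surface}
\label{quadric}

\subsection{The bundle attached to a pair of subspaces}

\begin{defi}
Two subspaces $P_1,P_2$ of a hermitian vector space $V$ are {\em compatible} if the orthogonal projections onto them commute. Equivalently, their images in $V/(P_1\cap P_2)$ are orthogonal for the quotient metric.
\end{defi}

Let $S=\PP^1\times\PP^1\supset\C^2$, with coordinates $(z_1,z_2)$. Let $P_1,P_2$ be subspaces of a vector space $V$. Denote by $F(P_1,P_2)$ the sheaf of meromorphic $V$-valued functions on $S$ which are holomorphic on $\C^2$, have at most simple poles along the lines $\{z_i=\infty\}$, and whose image in $V/P_i$ has no pole along $\{z_i=\infty\}$.

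We can choose a decomposition
\begin{equation}
\label{dec}
V=\bigoplus_{a,b\in\{0,1\}}V_{ab},\qquad P_1=V_{10}\oplus V_{11},\qquad P_2=V_{01}\oplus V_{11}.
\end{equation}
Then $F(P_1,P_2)=\bigoplus V_{ab}\otimes\OO_S(a,b)$. The fiber at the origin is $V$. Note that
$$F(P_1,P_2)^{\oplus k}=F(P_1\otimes\C^k,P_2\otimes\C^k).$$

\subsection{Semi-positivity forces compatibility}

\begin{pr}
\label{commute}
Let $\Sigma\subset S$ be a finite set not containing the origin. Let $h$ be a Nakano-semi-positive metric on $F=F(P_1,P_2)$ over $S\setminus\Sigma$. Then $P_1$ and $P_2$ are compatible for the value of $h$ at the origin.
\end{pr}

\pf Let $F_1=\bigoplus_bV_{1b}\otimes\OO(1,b)$ and $F_2=\bigoplus_aV_{a1}\otimes\OO(a,1)$. Let $\Pi$ be the orthogonal projection of $F$ onto $F_1$. We first prove that $\Pi$ is holomorphic.

Consider a line $C=\{z_2=c\}$, with $c\in\C$, which misses $\Sigma$. On $C$ the bundle $F_1$ is a sum of copies of $\OO(1)$, and $F/F_1$ is trivial. Both terms on the right of (\ref{quot}) are non-negative and $\deg(F/F_1)|_C=0$, so both vanish. Therefore
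$$
D_1\Pi=D_{\bar1}\Pi=0,\qquad\Theta_h(F)(\partial_1\otimes v)=0\quad\hbox{for }v\in F_1^\perp.
$$
(Near $z_1=\infty$ we use $1/z_1$ as first coordinate.) These identities hold on the union of all such lines, which is open. A null vector of a semi-positive hermitian form lies in its kernel. Pairing $\partial_1\otimes v$ with $\partial_2\otimes F$ thus gives
\begin{equation}
\label{kernel}
R_{1\bar2}(1-\Pi)=0.
\end{equation}

Put $A=D_{\bar2}\Pi$. Since $F_1$ is holomorphic we have $A\Pi=0$. Differentiating $\Pi^2=\Pi$ then gives $A=\Pi A(1-\Pi)$. We have $D_{\bar1}A=D_{\bar2}D_{\bar1}\Pi=0$. Using $D_1\Pi=0$ and (\ref{kernel}), we also find
$$
D_1A=\Pi\,(D_1D_{\bar2}\Pi)\,(1-\Pi)=\Pi\,[R_{1\bar2},\Pi]\,(1-\Pi)=-\Pi R_{1\bar2}(1-\Pi)=0.
$$
So $A$ is parallel along $C$, and so is its adjoint $A^*$. Since $\Pi$ is parallel along $C$, the bundle $F_1^\perp|_C$ is a holomorphic sub-bundle isomorphic to $(F/F_1)|_C$. Hence $A^*:F_1|_C\to F_1^\perp|_C$ is a holomorphic map from a sum of copies of $\OO(1)$ to a trivial bundle. It must vanish. Thus $d''\Pi=0$ on a dense set, and by continuity on all of $S\setminus\Sigma$.

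Now take a line $\{z_1=c\}$ which misses $\Sigma$. On it there is no non-zero holomorphic map $F_2\to F/F_2$, so $\Pi(F_2)\subset F_2$ there. By continuity this inclusion holds at the origin. A self-adjoint operator which preserves $P_2$ commutes with the orthogonal projection onto $P_2$.
\fin

\subsection{Compatibility gives semi-positivity}

We need a converse with estimates that do not depend on the number of copies of the bundle.

Let $F$ be a vector bundle, and consider a family of metrics on the bundles $F^{\oplus k}$, where $k$ may vary. Write them as matrices, using a local holomorphic frame of $F$ repeated $k$ times. We call the family {\em bounded} if these matrices, their inverses, and their derivatives of order at most two are locally bounded in operator norm, uniformly over the family.

Boundedness is preserved by pull-back and by patching with a fixed partition of unity. On a compact manifold, a bounded family satisfies $\Theta\geq-C\omega$ on tensors of all ranks, with a single constant $C$.

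\begin{lm}
\label{model}
Fix $V,P_1,P_2$, a basis of $V$ and a number $\Lambda>1$. Let $G$ be a hermitian metric on $V\otimes\C^k$, with $\Lambda^{-1}\leq G\leq\Lambda$, for which $P_1\otimes\C^k$ and $P_2\otimes\C^k$ are compatible.

Then $F(P_1,P_2)^{\oplus k}$ has a Nakano-semi-positive metric $h_G$ which is constant and equal to $G$ on the unit bidisc. As $k$ and $G$ vary, the $h_G$ form a bounded family.
\end{lm}

\pf Fix a smooth subharmonic function $\psi$ on $\C$ which vanishes on the unit disc and such that $\psi-\log|z|^2$ is constant near infinity. By compatibility, $V\otimes\C^k$ has a $G$-orthogonal decomposition of type (\ref{dec}). Let $\pi_{ab}$ be its projections, and set
$$
|v|^2_{h_G}=\sum_{a,b}e^{-a\psi(z_1)-b\psi(z_2)}\,|\pi_{ab}v|_G^2 .
$$
With this metric the bundle is an orthogonal sum of semi-positive line bundles, so it is Nakano-semi-positive.

For the bounds, fix one decomposition (\ref{dec}) of $V$, and let $p_{ab}$ be its projections tensored with the identity of $\C^k$. The norms of the $p_{ab}$ and $\pi_{ab}$ are bounded independently of $k$ and $G$. This settles the matter over $\C^2$.

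The products $\pi_{a'b'}p_{ab}$ and $p_{a'b'}\pi_{ab}$ vanish unless $a\leq a'$ and $b\leq b'$. Near $(\infty,\infty)$ the two decompositions give the trivializations $\sum z_1^az_2^bp_{ab}$ and $\sum z_1^az_2^b\pi_{ab}$. The bounds are evident in the second one. The transition matrices between the two are
$$
\sum z_1^{a-a'}z_2^{b-b'}\pi_{a'b'}p_{ab}\qquad\hbox{and}\qquad\sum z_1^{a-a'}z_2^{b-b'}p_{a'b'}\pi_{ab}.
$$
These are polynomials in $1/z_1,1/z_2$ with uniformly bounded coefficients, so the bounds also hold in the first trivialization. At the other points at infinity the argument is the same, omitting the powers of the coordinate which stays finite.
\fin

\section{Universality}

\subsection{From equations to subspaces}

A {\em unitary system} is a finite set of equations $f(U_1,\ldots,U_p,U_1^*,\ldots,U_p^*)=0$, where each $f$ is a non-commutative polynomial with complex coefficients. A {\em solution of size $k$} is a solution with all $U_a\in U(k)$.

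\begin{defi}
A {\em configuration} is a vector space $V$ with finitely many pairs of subspaces $(P_{j1},P_{j2})$, $1\leq j\leq m$. A hermitian metric on $V\otimes\C^k$ is {\em admissible} if $P_{j1}\otimes\C^k$ and $P_{j2}\otimes\C^k$ are compatible for every $j$.
\end{defi}

\begin{pr}
\label{encode}
For every unitary system there is a configuration in some $V=\C^r$ such that, for each $k\geq1$, the following are equivalent.

\smallskip
{\rm (i)} The system has a solution of size $k$.

\smallskip
{\rm (ii)} $V\otimes\C^k$ has an admissible metric $G$ with $\frac12\leq G\leq5r$.

\smallskip
{\rm (iii)} $V\otimes\C^k$ has an admissible metric.
\end{pr}

\pf Introduce new unknowns for the identity, for the subwords of the monomials that occur, and for their adjoints. We may then assume that the unknowns are $U_0,\ldots,U_p$ and that the equations are $U_0=I$ together with equations of the two types
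\begin{equation}
\label{normal}
U_a^*U_b=U_c,\qquad\qquad\sum_a\lambda_aU_a=0\quad(\lambda\neq0).
\end{equation}
We include $U_a^*U_a=U_0$ for every $a$, so that any matrix solution is unitary.

A hermitian form $G$ on $V\otimes\C^k$ is given by $k\times k$ blocks $G(x,y)$, for $x,y\in V$. They are antilinear in $x$, linear in $y$, and satisfy $G(y,x)=G(x,y)^*$. The basis of $V$ will consist of vectors $e,v_0,\ldots,v_p,w_0,\ldots,w_p$ and of some auxiliary vectors. Compatibility allows us to impose three kinds of conditions.

\smallskip
(a) If $x$ and $y$ are linearly independent, the pair $(\C x,\C y)$ imposes $G(x,y)=0$.

\smallskip
(b) The pair $(\langle e,v_0,\ldots,v_p\rangle,\langle e,w_0,\ldots,w_p\rangle)$ imposes
$$G(v_a,w_b)=G(v_a,e)\,G(e,e)^{-1}G(e,w_b)\qquad\hbox{for all }a,b.$$

(c) To impose $G(x,y)=G(x',y')$, add two new basis vectors $\alpha,\beta$ and use (a) four times:
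$$
G(x-\alpha,y)=G(\alpha,y-\beta)=G(\alpha-x',\beta)=G(x',\beta-y')=0 .
$$

We impose (b). Using (a) and (c), we also impose
$$
G(e,w_0-e)=0,\qquad G(e,v_a)=G(e,w_a)\quad\hbox{for all }a,
$$
and, for each equation in (\ref{normal}), the corresponding condition
$$
G(v_a,w_b)=G(e,w_c)\qquad\hbox{or}\qquad G\Big(e,\sum\lambda_aw_a\Big)=0.
$$
This defines the configuration. The implication (ii)$\Rightarrow$(iii) is trivial.

\smallskip
(iii)$\Rightarrow$(i). A change of basis in $\C^k$ preserves admissibility, so we may assume $G(e,e)=I$. Put $U_a=G(e,w_a)$. Then $U_0=I$, $G(v_a,e)=U_a^*$ and $G(v_a,w_b)=U_a^*U_b$. Hence (\ref{normal}) holds.

\smallskip
(i)$\Rightarrow$(ii). Put
$$G(e,e)=I,\qquad G(e,v_a)=G(e,w_a)=U_a,\qquad G(v_a,w_b)=U_a^*U_b.$$
For each use of (c), put $G(\alpha,y)=G(\alpha,\beta)=G(x',\beta)=G(x,y)$. Define the transposed blocks by adjunction. Set the remaining off-diagonal blocks equal to $0$, and the remaining diagonal blocks equal to $(3r+1)I$.

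All the conditions hold, and every off-diagonal block has norm at most one. Hence $G\leq4r+1\leq5r$. Write a vector as $\xi=(\xi_0,\xi')$, where $\xi_0$ is its component along $e$. Then
$$
|\xi|_G^2\geq|\xi_0|^2-2\sqrt r\,|\xi_0||\xi'|+(2r+1)|\xi'|^2\geq\tfrac12|\xi|^2 .
$$
\fin

\subsection{From subspaces to a threefold}

\begin{tm}
\label{main}
For every unitary system there are a non-singular rational projective threefold $X$ and a vector bundle $E$ on $X$ with the following property. For every $k\geq1$, the bundle $E^{\oplus k}$ is Nakano-semi-positive if and only if the system has a solution of size $k$.
\end{tm}

\pf Take the configuration of Proposition \ref{encode}, and put $F_j=F(P_{j1},P_{j2})$.

\medskip
\noindent
STEP I. {\em A sheaf on $S^m$.}
Let $\FF$ be the coherent sheaf of meromorphic $V$-valued functions on $S^m$ which are holomorphic on $(\C^2)^m$ and which, for each $j$, satisfy the pole conditions defining $F_j$ along the two divisors at infinity of the $j$-th factor.

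Let $\Omega_j$ be the open set where all coordinates but the $j$-th lie in the unit bidisc, and let $\Omega=\bigcup\Omega_j$. Then $\FF={\rm pr}_j^*F_j$ on $\Omega_j$. In particular $\FF$ is locally free on $\Omega$. The set $\Omega_j$ contains the $j$-th {\em axis} $\{0\}\times\cdots\times S\times\cdots\times\{0\}$.

Let $G$ be as in Proposition \ref{encode}.(ii). Pull back the metric of Lemma \ref{model} from $F_j^{\oplus k}$ to $\Omega_j$. For $i\neq j$, the set $\Omega_i\cap\Omega_j$ is the unit polydisc, where all these metrics equal $G$. So they glue to a Nakano-semi-positive metric $h_G$ on $\FF^{\oplus k}|_\Omega$. These metrics form a bounded family.

\medskip
\noindent
STEP II. {\em The threefold.}
In $\C^3$, with coordinates $(z_1,z_2,s)$, consider the line $\ell=\{z_1=z_2=0\}$ and the planes $H_j=\{s=j\}$, $1\leq j\leq m$. Let $x_j=\ell\cap H_j$. Choose polynomials $\lambda_j(s)$ with $\lambda_j(i)=\delta_{ij}$, and define
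$$
g:\C^3\to S^m,\qquad g(z_1,z_2,s)=\big(\lambda_j(s)z_1,\lambda_j(s)z_2\big)_{1\leq j\leq m}.
$$
This map sends $\ell$ to the origin and identifies $H_j$ with the affine part of the $j$-th axis.

By flattening and resolution of singularities, there is a non-singular projective compactification $X_1$ of $\C^3$ on which $g$ is a morphism and $E_1=g^*\FF/{\rm torsion}$ is locally free. Over $g^{-1}(\Omega)$ we have $E_1=g^*\FF$. Let $Z\subset X_1$ be the closure of $\ell\cup\bigcup H_j$. Then $g(Z)$ lies in the union of the axes, and hence in $\Omega$.

Choose a very ample line bundle on $X_1$ whose sections vanishing on $Z$ embed $X_1\setminus Z$. Let $\sigma_1,\ldots,\sigma_q$ be a basis of these sections, and let $\sigma_0$ be a section which vanishes at none of the $x_j$. Resolve the rational map $[\sigma_0:\cdots:\sigma_q]$ by a birational morphism $\mu:X\to X_1$, with $X$ non-singular and projective, which is an isomorphism outside $Z\cap\{\sigma_0=0\}$.

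Let $L$ be the pull-back of $\OO_{\PP^q}(1)$ to $X$, with the Fubini--Study metric. Its curvature is semi-positive on $X$ and positive outside $\mu^{-1}(Z)$. The strict transforms of $\ell$ and of the $H_j$ are mapped to $[1:0:\cdots:0]$, so $\sigma_0$ trivializes $L$ on them. We set
$$
E=\mu^*E_1\otimes L^{\otimes c},
$$
where the integer $c>0$ is chosen in the next step.

\medskip
\noindent
STEP III. {\em A solution gives a metric.}
Fix a smooth metric $h_1$ on $\mu^*E_1$. Fix also a smooth function $0\leq\chi\leq1$, supported in $(g\mu)^{-1}(\Omega)$ and equal to $1$ on an open neighborhood $\Omega'$ of $\mu^{-1}(Z)$. The metrics
$$
\chi\,(g\mu)^*h_G+(1-\chi)\,h_1^{\oplus k}
$$
on $(\mu^*E_1)^{\oplus k}$ form a bounded family. Their curvature is therefore at least $-C\omega$, with $C$ independent of $k$ and $G$. On $\Omega'$ they are Nakano-semi-positive.

On the compact set $X\setminus\Omega'$ we have $\Theta(L)\geq\e\omega$ for some $\e>0$. Fix $c\geq C/\e$. Then $E^{\oplus k}$ is Nakano-semi-positive whenever the system has a solution of size $k$.

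\medskip
\noindent
STEP IV. {\em A metric gives a solution.}
Let $h$ be a Nakano-semi-positive metric on $E^{\oplus k}$. The strict transform of $\ell$ is a compact curve, and on it $E^{\oplus k}$ is the trivial bundle with fiber $V\otimes\C^k$. The squared dual norm of a constant covector is subharmonic on this curve, hence constant. So $h$ takes the same value $G$ at all the points $x_j$.

The rational map $S\dashrightarrow X$ given by $(z_1,z_2)\mapsto(z_1,z_2,j)$ is a morphism outside a finite set, and this set does not contain the origin. The pull-back of $E$ by this map is $F_j$. By Proposition \ref{commute}, the subspaces $P_{j1}\otimes\C^k$ and $P_{j2}\otimes\C^k$ are compatible for $G$. Thus $G$ is admissible, and Proposition \ref{encode} provides a solution of size $k$.
\fin

\subsection{Summands, covers and algorithms}

From now on $T$ is an elliptic curve, $\tau$ is a line bundle of order two on $T$, and $T'\to T$ is the \'etale double cover which trivializes $\tau$.

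\begin{cor}
\label{conseq}
{\rm (1)} Every set of positive integers closed under addition has the form
$$\{k\,:\,E^{\oplus k}\hbox{ is Nakano-semi-positive}\}$$
for some vector bundle $E$ on a non-singular rational projective threefold. In particular, $E\oplus E$ can be Nakano-semi-positive while $E$ is not.

\smallskip
{\rm (2)} There is a vector bundle on a non-singular projective fourfold which is not Nakano-semi-positive, but becomes so on an \'etale double cover.

\smallskip
{\rm (3)} There is no algorithm which, given a non-singular projective threefold and a vector bundle $E$ on it, both defined over $\mathbb Q$, decides whether $E^{\oplus k}$ is Nakano-semi-positive for some $k\geq1$.
\end{cor}

\pf (1). The empty set comes from the equation $U_1=0$. Any other such set has finitely many generators $k_1,\ldots,k_s$. The algebra $\prod M_{k_i}(\C)$ has a basis of unitary elements $u_0=1,u_1,\ldots,u_p$. Consider the system consisting of $U_0=I$ and of the equations which express each $u_a^*u_b$ in this basis. Its solutions are the unital $*$-representations of the algebra. Their sizes are exactly the sums of the $k_i$.

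\smallskip
(2). Let $E\oplus E$ be Nakano-semi-positive on $X$ while $E$ is not. On $X\times T$ consider $E\oplus(E\otimes\tau)$. Its pull-back to $X\times T'$ is Nakano-semi-positive.

Suppose that the bundle itself has a Nakano-semi-positive metric. As in STEP IV, the pull-back of this metric is constant on each curve $\{x\}\times T'$. The off-diagonal block changes sign under the covering involution, so it vanishes. The two summands are therefore orthogonal. Hence $E$ is Nakano-semi-positive, a contradiction.

\smallskip
(3). There is no algorithm which decides, given a finitely presented group and a central element $J$ with $J^2=1$, whether $J$ acts non-trivially in some finite-dimensional unitary representation (\cite{Sl}, Corollary 1.4 and Theorem 3.2). By passing to the $(-1)$-eigenspace of $J$, this is the problem of whether the relations of the group, together with $J=-I$, have a unitary solution of some size.

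For such a system the construction of Theorem \ref{main} is effective over $\mathbb Q$. The configuration is explicit, and flattening and resolution are algorithmic. The functions $\psi$ and $\chi$ and the metrics $h_1$ and $\omega$ can be given by explicit formulas. The constants $C$ and $\e$, and hence $c$, are then obtained by bounding finitely many explicit functions on compact sets. An algorithm as in (3) would thus solve the problem above.
\fin

\section{Descent and $t$-nef vector bundles}

The metrics that define $t$-nefness may degenerate as $\e\to0$, so we can no longer compare their values at single points. We use instead a flat connection with dense monodromy, which forces the metrics to have a smooth limit.

\subsection{The null correlation bundle}

Fix $t\geq2$ and an odd integer $n>t$. Let $W$ be a hermitian space with orthonormal basis $e_0,\ldots,e_n$. Let $\sigma$ be the symplectic form whose non-zero values on the basis are, up to skew-symmetry,
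$$\sigma(e_0,e_n)=\sigma(e_1,e_2)=\cdots=\sigma(e_{n-2},e_{n-1})=1.$$
Let $K$ be the compact group of unitary maps which preserve $\sigma$.

On the space $\PP^n$ of lines in $W$, let $\KK\subset W\otimes\OO$ be the $\sigma$-orthogonal of $\OO(-1)$, and put
$$\QQ=(W\otimes\OO)/\OO(-1),\qquad\NN=\KK/\OO(-1)\subset\QQ.$$
Then $\KK\simeq\QQ^*$, and $\NN$ is the null correlation bundle, of rank $n-1$. The group $K$ acts transitively on $\PP^n$, and the stabilizer of a point acts irreducibly on the fiber of $\NN$. There is a $K$-equivariant exact sequence
\begin{equation}
\label{monad}
0\to\KK\to\NN\oplus(W\otimes\OO)\to\QQ\to0,
\end{equation}
with maps $v\mapsto([v],v)$ and $(\nu,w)\mapsto[w]-\nu$.

\begin{lm}
\label{curv}
The natural $K$-invariant metrics on $\KK(t)$ and $\QQ(t)$ are $t$-semi-positive. The one on $\NN(t)$ is not.
\end{lm}

\pf We compute at $[e_0]$, in the chart $[e_0+\sum z_ie_i]$. Let $u_{ij}$ be the coefficients of a tensor $u$ in the basis $\partial_i\otimes e_j$, or $\partial_i\otimes e_j^*$ in the case of $\QQ^*$. The standard formulas are
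$$
\Theta(\QQ(t))(u)=t|u|^2+\sum u_{ij}\bar u_{ji},\qquad\Theta(\QQ^*(t))(u)=t|u|^2-\Big|\sum u_{ii}\Big|^2 .
$$
The first form is non-negative. So is the second on tensors of rank at most $t$, because $|{\rm tr}\,u|^2\leq{\rm rank}(u)\,|u|^2$.

Put $\sigma_{ij}=\sigma(e_i,e_j)$. The vectors $e_j-(\sum_iz_i\sigma_{ij})e_n$, for $1\leq j\leq n-1$, form a local frame of $\NN\subset\QQ$. Hence (\ref{sub}) gives
$$
\Theta(\NN(t))(u)=t|u|^2+\sum u_{ij}\bar u_{ji}-\Big|\sum u_{ij}\sigma_{ij}\Big|^2 .
$$
Take $u_{ij}=\sigma_{ij}$ for $1\leq i\leq t$, and $u_{ij}=0$ for $i>t$. This tensor has rank $t$, and the value of the form on it is $t^2-2\lfloor t/2\rfloor-t^2<0$.
\fin

\begin{rmk}
{\rm
By (\ref{monad}) and Lemma \ref{curv}, the bundle $\NN(t)\oplus\OO(t)^{\oplus(n+1)}$ is $t$-nef. Suppose that $t$ is even and $n=t+1$. Then the summand $\NN(t)$ is not $t$-nef. Indeed, it has rank $t$, so $\NN(t+1)$ would otherwise be Nakano-positive. This contradicts Nakano's vanishing theorem, since
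$$H^1(K_{\PP^n}\otimes\NN(t+1))=H^1(\NN(-1))\simeq H^1(\Omega^1_{\PP^n})\neq0.$$
So the ``only if'' part of \cite{dC}, Proposition 3.2.4.(5), already fails on $\PP^3$. The argument given there requires the summands to be orthogonal. This holds in its application to tensor representations, and the vanishing and effective theorems of \cite{dC} are not affected.
}
\end{rmk}

\subsection{Limits of almost semi-positive metrics}

Choose a compact curve $B$ of large genus and a homomorphism $\rho:\pi_1(B)\to K$ with dense image. Let $\tilde B$ be the universal cover of $B$, and set
$$
X=\big((\tilde B\times\PP^n)/\pi_1(B)\big)\times T .
$$
This is a projective manifold. A $K$-equivariant bundle on $\PP^n$ induces a bundle on $X$, which we denote by the same symbol. An invariant metric induces a metric on it, which we call {\em standard}. Locally on $X$, the bundle and the metric are pull-backs from $\PP^n$.

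We shall use the following compactness property, valid on any compact manifold. Let $g_j$ be metrics on a bundle $F$ with $\Theta_{g_j}\geq_1-\e_j\omega$, where $\e_j\to0$. Suppose that the dual metrics $g_j^*$ are bounded in $L^1$. Then:

\smallskip
\noindent
$(*)$ {\em The $g_j^*$ are uniformly bounded. A subsequence converges a.e.\ and in $L^1$ to a semi-definite form $H$, and $H(\xi,\xi)$ is a.e.\ equal to a psh function for every local holomorphic section $\xi$ of $F^*$.}

\smallskip
\noindent
Indeed, if $\omega\leq id'd''\varphi$ locally, then the functions $e^{\e_j\varphi}|\xi|^2_{g_j^*}$ are psh. The assertion follows from the mean value inequality, the compactness of psh functions in $L^1_{\rm loc}$, and polarization.

\begin{lm}
\label{rigid}
Let $F$ be $\NN(t)$ or a line bundle $\OO(d)$ on $X$, with standard metric $h_0$. Let $g_j$ be metrics on $F$ with $\Theta_{g_j}\geq_1-\e_j\omega$, where $\e_j\to0$. After passing to a subsequence and multiplying each $g_j$ by a positive constant, the following hold:
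$$
g_j\to h_0\hbox{ a.e.},\qquad g_j\geq C^{-1}h_0,\qquad\{g_j\}\hbox{ is bounded in }L^p\hbox{ for all }p<\infty.
$$
\end{lm}

\pf Normalize so that the trace of $g_j^*$ with respect to $h_0^*$ has mean value ${\rm rank}\,F$. Let $H$ be a limit as in $(*)$. We claim that $H=h_0^*$.

Fix a vector $\xi$ in the total space of $F^*$ over $\PP^n$. For $b\in\tilde B\times T$ and $\kappa\in K$ put $u(b,\kappa)=H_b(\kappa\xi,\kappa\xi)$. This function is defined a.e., is bounded, and is psh in $b$ in the sense of distributions. It satisfies
$$u(\gamma b,\rho(\gamma)\kappa)=u(b,\kappa)\qquad\hbox{for }\gamma\in\pi_1(B).$$
For a smooth function $\theta\geq0$ on $K$, let
$$u_\theta(b,\kappa)=\int_Ku(b,\kappa')\,\theta(\kappa^{-1}\kappa')\,d\kappa',$$
where for each $\kappa$ we take the psh representative in $b$. The function $u_\theta$ has the same invariance as $u$. It is Lipschitz in $\kappa$, uniformly in $b$. It is therefore upper semi-continuous on the compact space $(\tilde B\times T\times K)/\pi_1(B)$, and attains its maximum at some point $(b_0,\kappa_0)$.

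By the maximum principle, $u_\theta$ takes this value at $(b,\kappa_0)$ for all $b$. It then takes this value at all the points $(b,\rho(\gamma)\kappa_0)$. Since $\rho$ has dense image, $u_\theta$ is constant. As $\theta$ is arbitrary, $u$ is constant a.e. Thus $H$ is induced by a $K$-invariant form. Schur's Lemma and the normalization give $H=h_0^*$.

The first two assertions now follow from $(*)$. The functions $\varphi_j=\log(\det g_j^*/\det h_0^*)$ are uniformly bounded above, satisfy $id'd''\varphi_j\geq-C\omega$, and tend to $0$ a.e. Hence they tend to $0$ in $L^1$. By uniform integrability (\S1), the $e^{-\varphi_j}$ are bounded in every $L^p$. Cramer's rule gives $g_j\leq Ce^{-\varphi_j}h_0$, which proves the last assertion.
\fin

Let $h$ be a metric on a direct sum $E_1\oplus E_2$. Let $q$ and $q'$ be the quotient metrics on $E_1$ and $E_2$, and let $s$ be the restriction of $h$ to $E_1$. The duals of $q$ and $q'$ are the diagonal blocks of $h^*$. Put
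$$
\delta(h)=\frac{\det h}{\det q\,\det q'}=\frac{\det s}{\det q}.
$$
Every eigenvalue of $s$ with respect to $q$ is at least one, so
\begin{equation}
\label{pinch}
q\leq s\leq\delta(h)\,q .
\end{equation}

\begin{lm}
\label{angle}
Let $h_j$ be metrics on $\OO_T^{\oplus a}\oplus\tau^{\oplus b}$ with $\Theta_{h_j}\geq_1-\e_j\omega$, where $\e_j\to0$. Then $\delta(h_j)\to1$ in measure on $T$.
\end{lm}

\pf Constant automorphisms of the two summands do not change $\delta(h_j)$. We may therefore assume that, in flat unitary frames, both diagonal blocks of $h_j^*$ have mean value $I$.

By $(*)$, every subsequence has a further subsequence which converges a.e.\ and in $L^1$ to some $H$. The pull-back of $H$ to $T'$ is constant, because subharmonic functions on $T'$ are constant. Its off-diagonal block is odd under the covering involution, so it vanishes. Hence $H=I$, and $\delta(h_j)\to1$ a.e.\ along this subsequence.
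\fin

\subsection{The failure of descent}

\begin{tm}
\label{descent}
Let $t\geq2$ and let $X$ be as above. Put
$$E_1=\NN(t),\qquad E_2=W\otimes\OO(t)\otimes\tau,\qquad E=E_1\oplus E_2.$$
Then $E$ is not $t$-nef, but its pull-back to the \'etale double cover $X\times_TT'$ is $t$-nef. Moreover, $E_1$ is a direct summand of a $t$-nef bundle on $X$ and is not itself $t$-nef.
\end{tm}

\pf By (\ref{monad}) and Lemma \ref{curv}, the bundle $E_1\oplus(E_2\otimes\tau)$ is an extension of two $t$-semi-positive bundles on $X$. So it is $t$-nef. It has the same pull-back to $X\times_TT'$ as $E$.

The bundle $E_2$ is Nakano-semi-positive. Hence, if $E_1$ were $t$-nef, then $E$ would be $t$-nef too. It remains to show that $E$ is not $t$-nef.

Suppose that there are metrics $h_j$ on $E$ with $\Theta_{h_j}\geq_t-\e_j\omega$ and $\e_j\to0$. Define $q_j,q_j',s_j$ as above, and let $h_0$ be the standard metric on $E_1$. We pass to subsequences freely.

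\medskip
\noindent
STEP I. {\em Both $q_j$ and $s_j$ tend to $h_0$.}
By (\ref{quot}), the metrics $q_j$ and $q_j'$ have curvature $\geq_1-\e_j\omega$. After rescaling $h_j$, we may assume that the conclusions of Lemma \ref{rigid} hold for $q_j$.

Since $n+1$ is even, the determinants of $E$, $E_1$ and $E_2$ have the form $\OO(d)$. Apply Lemma \ref{rigid} to $\det h_j$, $\det q_j$ and $\det q_j'$. We obtain constants $c_j>0$ such that $\delta(h_j)/c_j$ tends to $1$ a.e.\ and is bounded in every $L^p$.

On the other hand, Lemma \ref{angle} applies on each curve $\{y\}\times T$ in $X$. By Fubini's Theorem and dominated convergence, $\delta(h_j)\to1$ in measure on $X$. Therefore $c_j\to1$.

By (\ref{pinch}), the metrics $s_j$ tend to $h_0$ a.e.\ and are bounded in $L^2$. Hence $s_j\to h_0$ in $L^1$.

\medskip
\noindent
STEP II. {\em Restriction to a $t$-dimensional ball.}
By Lemma \ref{curv}, $\Theta_{h_0}(E_1)$ is negative on some tensor of rank $t$. So there is a relatively compact coordinate neighborhood $\BB\times\BB'$, with $\BB\subset\C^t$ a ball, such that $h_0$ is not Nakano-semi-positive on any slice $\BB\times\{z'\}$.

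By Fubini's Theorem we can choose a subsequence and a slice on which $q_j\to h_0$ a.e.\ and $s_j\to h_0$ in $L^1$. Identify this slice with $\BB$. Choose a bounded smooth function $\varphi$ on $\BB$ with $\omega\leq id'd''\varphi$. Every tensor in $T_\BB\otimes E$ has rank at most $t$, so $h_je^{-\e_j\varphi}$ is Nakano-semi-positive on $\BB$.

\medskip
\noindent
STEP III. {\em The metric $h_0$ satisfies $(L^2)$ on $\BB$.}
Let $\psi$ and $f$ be as in $(L^2)$, with $f$ taking values in $E_1$. Solve $d''u=f$ in $E$, with the estimate for $h_je^{-\e_j\varphi}$. Let $u_j$ be the $E_1$-component of the solution. Then $d''u_j=f$ and
$$
\int_\BB|u_j|^2_{q_j}\,e^{-\psi-\e_j\varphi}dV\leq\int_\BB|f|^2_{s_j}\,e^{-\psi-\e_j\varphi}dV .
$$
The right side tends to $M=\int_\BB|f|^2_{h_0}e^{-\psi}dV$. Since $q_j\geq C^{-1}h_0$, a subsequence of the $u_j$ converges weakly in $L^2_{\rm loc}$ to a form $u$ with $d''u=f$.

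Let $A\subset\BB$ be a compact set on which $q_j\to h_0$ uniformly. Weak lower semi-continuity gives $\int_A|u|^2_{h_0}e^{-\psi}dV\leq M$. By Egorov's Theorem, an increasing sequence of such sets exhausts $\BB$ up to a set of measure zero. So the same bound holds over $\BB$.

Thus $(E_1,h_0)$ satisfies $(L^2)$ on $\BB$. By \cite{DNWZ}, $h_0$ is Nakano-semi-positive there. This contradicts the choice of the slices in STEP II.
\fin

\begin{qu}
{\rm
Is a direct summand of a Nakano-positive bundle Nakano-positive? Does $N$-nefness descend along finite surjective maps?
}
\end{qu}

\bigskip
\noindent
2020 {\em Mathematics Subject Classification}. 32L15, 32L20, 14J60, 32U05, 03D35.

\noindent
{\em Key words and phrases}. Nakano semi-positivity, $t$-nef vector bundle, descent, universality, undecidability.

\end{document}
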